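# Uniqueness and nondegeneracy for Hamiltonian Schrödinger systems of every order at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal P=\prod_j(-\Delta+a_j)^{s_j}$ with $a_j>0$ and real $s_j\ge1$. We classify the positive decaying solutions of $\mathcal Pu=v^p$, $\mathcal Pv=u^q$ in $\mathbb R^N$, for all $N\ge 1$ and all $p,q>0$ with $pq>1$. Below the critical hyperbola there is exactly one solution up to translation, and it is nondegenerate. Otherwise there is none. This extends Kwong's theorem to $(1-\Delta)^su=u^p$ for every real $s\ge1$. It also gives uniqueness of extremals in the subcritical Sobolev inequalities for Bessel potentials of order at least two.

## 1. Introduction

Let $N\ge1$ and
$$\mathcal P=\prod_{j=1}^m(-\Delta+a_j)^{s_j},\qquad a_j>0,\quad s_j\in[1,\infty),\quad s=\sum_js_j .$$
We study the system
$$\mathcal Pu=v^p,\qquad \mathcal Pv=u^q\qquad\text{in }\mathbb R^N. \tag{1}$$
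A *solution* is a pair of positive continuous functions that tend to zero at infinity and satisfy (1) as tempered distributions. We assume no symmetry, no minimality and no bound on the Morse index.

**Theorem 1.** *Let $p,q>0$ with $pq>1$, and put $d=1-\frac1{p+1}-\frac1{q+1}>0$.*

*(a) If $Nd<2s$, then (1) has exactly one solution up to translation. Its components are smooth, radial about a common point and strictly decreasing. If $Nd\ge2s$, there is no solution.*

*(b) The solution is nondegenerate. That is, if $\varphi,\psi\in L^2+L^\infty$ solve*
$$\mathcal P\varphi=pv^{p-1}\psi,\qquad \mathcal P\psi=qu^{q-1}\varphi$$
*in distributions, then $(\varphi,\psi)=(\xi\cdot\nabla u,\ \xi\cdot\nabla v)$ for some $\xi\in\mathbb R^N$.*

**Corollary 2.** *If $p>1$ and $(N-2s)p<N+2s$, then $\mathcal Pu=u^p$ has exactly one positive decaying solution up to translation. The kernel of $\mathcal P-pu^{p-1}$ in $L^2$ is spanned by $\partial_1u,\dots,\partial_Nu$.*

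**Corollary 3.** *Each of the following sharp inequalities has exactly one real extremal, up to translations and scalar multiples:*
$$\|\phi\|_{t_1}\le C\|\mathcal P\phi\|_{t_0}\qquad\Big(1<t_0<t_1<\infty,\ \ \tfrac1{t_0}-\tfrac1{t_1}<\tfrac{2s}N\Big),$$
$$\|\phi\|_{t}\le C\|\mathcal P^{1/2}\phi\|_{2}\qquad\Big(2<t<\infty,\ \ \tfrac12-\tfrac1t<\tfrac sN\Big).$$

### Previous results

For $\mathcal P=1-\Delta$ and $p=q$, uniqueness is Kwong's theorem [Kw].

For $\mathcal P=1-\Delta$ and $p\ne q$, (1) is the classical Hamiltonian Schrödinger system. Existence and symmetry for $p,q>1$ are due to de Figueiredo–Yang [FY], Sirakov [Si] and Busca–Sirakov [BS]. Ground states in the range $pq>1$ were studied by Bonheure, Moreira dos Santos and Ramos [BSR]; see also the survey [BST]. Uniqueness has been a long-standing question, since the mass terms destroy the scaling argument used for the Lane–Emden system.

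An, Chern and Shi [ACS] proved uniqueness for certain cooperative systems in dimension one. A recent preprint of Q. Guo [G] on multi-peak solutions uses a classification of the positive solutions of the autonomous second-order system. I have not been able to check the exact range of that classification, and I claim no priority for the case $\mathcal P=1-\Delta$, $p,q>1$.

Less is known in higher order, even for a single equation. Ma and Chen [MC] proved radial symmetry for the Bessel potential equation. For $(-\Delta+a_1)(-\Delta+a_2)u=u^p$, uniqueness and nondegeneracy are known in dimension one [AT, BCSN]. They are also known for ground states when the fourth-order term is a small perturbation [BCSN].

Recent preprints prove uniqueness of all positive solutions for the Choquard equation [FLZ, XZZ] and for a quadratic gradient system [CW]. Those equations do not include (1).

### What is new

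To my knowledge, the uniqueness and nondegeneracy statements are new in the following cases.

- Every order $2s>2$, integer or not, for both the system and the single equation, apart from the fourth-order cases just listed.
- The second-order system with $\min(p,q)\le1$. When $\min(p,q)<1$, one nonlinearity is not Lipschitz and the linearized system has an exponentially growing coefficient.

As a by-product, the case $m=2$, $s_1=s_2=1$ of Corollary 2 answers the uniqueness and nondegeneracy question left open in [BCSN]. We do not treat exponents $s_j<1$, or different operators in the two equations.

### Method

We start from the idea of Bonheure, Casteras, Moreira dos Santos and Nascimento [BCSN]. They factor the operator into Helmholtz operators and use the comparison principle of each factor. They also study nondegeneracy through the eigenvalue problem weighted by the solution.

Here the factorization shows that $\mathcal P^{-1}$ preserves the monotonicity of *ratios* of radial functions, a form of total positivity [Ka]. So the second radial eigenfunction, divided by the solution, can be chosen monotone. We test the dilation identity against it. This identity is central in [FLS], and pairing it with a monotone eigenfunction is also the scheme of [FLZ, CW].

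For (1), the dilation identity contains a nonlocal term with no evident sign. We determine its sign by proving that every solution is log-convex in $|x|^2$, and by proving a correlation inequality for pairs of such functions. That inequality extends one of Chen and Wang [CW], which concerns a single Gaussian mixture.

Finally, we show that every solution attracts Boyd's power iteration [Bo]. Uniqueness then follows from connectedness. This is a dynamical relative of the two-well argument of [XZZ].

**Conventions.** By scaling and relabelling, we assume $a_1=\min_j a_j=1$ and $p\le q$. Thus $q>1$. We put $\bar p=\min(p,1)$, so that $\bar pq>1$. Radial functions are identified with functions of $r=|x|$, and a prime on such a function denotes $d/dr$.

## 2. The operator $K=\mathcal P^{-1}$

Let $\nu$ be the convolution on $(0,\infty)$ of the functions $\tau^{s_j-1}e^{-a_j\tau}/\Gamma(s_j)$. Then
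$$Kf=\int_0^\infty e^{\tau\Delta}f\,\nu(\tau)\,d\tau=G*f,$$
where $G$ is positive, radial and strictly decreasing. The symbol of $\mathcal P$ and its reciprocal are multipliers of the Schwartz space. Hence (1) is equivalent to
$$u=Kv^p,\qquad v=Ku^q. \tag{2}$$

We have $\nu(\tau)\le C\tau^{s-1}e^{-\tau}$ for all $\tau$, and $\nu(\tau)\ge ce^{-\tau}$ for $\tau\ge2$. The explicit heat kernel therefore gives
$$(G+|\nabla G|)e^{\kappa|x|}\in L^1\quad(\kappa<1),\qquad G(x)\ge c(1+|x|)^{-N/2}e^{-|x|}. \tag{3}$$
For the lower bound, integrate over $2\le\tau-|x|/2\le3$. Also $G\in L^t$ when $N(1-1/t)<2s$. By Young's inequality,
$$K:L^{1/\alpha}\to L^{1/\beta}\ \text{ is bounded if }0\le\beta\le\alpha\le1\text{ and }\alpha-\beta<2s/N. \tag{4}$$

**Lemma 4.** *The function $\eta=-\nu^{-1}\frac{d}{d\tau}(\tau\nu)$ is strictly increasing, and $-s<\eta(\tau)\le C\tau$.*

*Proof.* Let $X_j$ be independent gamma variables with shape $s_j$ and rate $a_j$. Write $\nu(\tau)=\tau^{s-1}\int e^{-\tau\, a\cdot y}\,d\omega(y)$, where $\omega$ is a multiple of the Dirichlet measure with parameters $s_j$ on the unit simplex. Differentiating gives
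$$\eta(\tau)=-s+\tau+\mathbb E\Big[\sum_j(a_j-1)X_j\ \Big|\ \sum_jX_j=\tau\Big].$$
The bounds follow. Efron's theorem [E] states that if the $X_j$ are independent with log-concave densities and $F$ is nondecreasing in each variable, then $\mathbb E[F(X)\mid\sum X_j=\tau]$ is nondecreasing in $\tau$. It applies because $s_j\ge1$ and $a_j\ge1$. ∎

**Lemma 5.** *Let $f>0$ and $g$ be bounded radial functions, with $g$ nondecreasing. Then $K(fg)/Kf$ is nondecreasing.*

*Proof.* This property of an operator passes to compositions. So it suffices to treat $(-\Delta+a)^{-\beta}$ with $1\le\beta<2$.

Suppose that $Lf(r)=\int_0^\infty \mathcal G(r,\rho)f(\rho)\rho^{N-1}d\rho$ with $\mathcal G>0$. Suppose also that $\mathcal G$ is TP$_2$, which means $\det[\mathcal G(r_i,\rho_j)]\ge0$ for $r_1<r_2$ and $\rho_1<\rho_2$. Then $L$ has the property, because
$$L(fg)(r_2)Lf(r_1)-L(fg)(r_1)Lf(r_2)=\iint_{\rho_1<\rho_2}\det[\mathcal G(r_i,\rho_j)]\,\big(g(\rho_2)-g(\rho_1)\big)\prod_{j=1}^2f(\rho_j)\rho_j^{N-1}d\rho_j .$$

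*The case $\beta=1$.* The radial kernel of $R_\lambda=(-\Delta+\lambda)^{-1}$ is
$$\mathcal G_\lambda(r,\rho)=i_\lambda(\min(r,\rho))\,k_\lambda(\max(r,\rho)).$$
Here $i_\lambda$ and $k_\lambda$ are positive radial solutions of $\Delta y=\lambda y$. The first is regular at $0$, the second decays at infinity, and $r^{N-1}(i_\lambda'k_\lambda-i_\lambda k_\lambda')=1$. Since $i_\lambda/k_\lambda$ increases, $\mathcal G_\lambda$ is TP$_2$.

*The case $1<\beta<2$.* For some $c>0$,
$$(-\Delta+a)^{-\beta}=c\int_0^\infty t^{-\beta}(R_a-R_{a+t})\,dt,$$
and $R_a-R_{a+t}=tR_aR_{a+t}$ has a positive kernel. By monotone convergence, it suffices to show that
$$\mathcal G=\int_{1/n}^nt^{-\beta}(\mathcal G_a-\mathcal G_{a+t})\,dt$$
is TP$_2$. This kernel is $C^1$ on $(0,\infty)^2$, because the jump of $\nabla\mathcal G_\lambda$ across the diagonal does not depend on $\lambda$.

For $y=i$ and for $y=k$,
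$$\big(r^{N-1}(y_{a+t}'y_a-y_{a+t}y_a')\big)'=t\,r^{N-1}y_{a+t}y_a>0 .$$
The differentiated quantity vanishes at $0$ when $y=i$, and at infinity when $y=k$. So $A_t=i_{a+t}/i_a$ increases and $B_t=k_{a+t}/k_a$ decreases. For $r<\rho$,
$$\mathcal G=i_a(r)k_a(\rho)M(r,\rho),\qquad M=\int_{1/n}^nt^{-\beta}\big(1-A_t(r)B_t(\rho)\big)\,dt>0 .$$
We have $M_r\le0\le M_\rho$ and $M_{r\rho}\ge0$. Therefore
$$\partial_r\partial_\rho\log\mathcal G=\frac{MM_{r\rho}-M_rM_\rho}{M^2}\ge0 .$$
By symmetry the same inequality holds for $r>\rho$. Since $\partial_r\log\mathcal G$ is continuous, it is nondecreasing in $\rho$ on all of $(0,\infty)$. This is the TP$_2$ property. ∎

## 3. Decay, compactness and symmetry

In Sections 3–5, $(u,v)$ is any solution, and we do not assume $Nd<2s$. Call a function *tame* if it is $O(e^{\varepsilon|x|})$ for every $\varepsilon>0$.

**Lemma 6.** *The functions $u$ and $v$ are smooth. The functions $(e^{|x|}v)^{\pm1}$, $(e^{\bar p|x|}u)^{\pm1}$, $\partial^\gamma u/u$ and $\partial^\gamma v/v$ are tame, for every multi-index $\gamma$.*

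*Proof.* Fix $\kappa\in(0,1)$ and let $\omega=\delta+e^{-\kappa|x|}$ with $\delta>0$. All constants below are independent of $\delta$. Since $\omega(x-y)\le e^{\kappa|y|}\omega(x)$, (3) gives $K\omega^t\le C\omega^t$ for $0<t\le1$.

Put $M=\sup v/\omega<\infty$. From $v^p\le Cv^{\bar p}$ we get $u\le C(M\omega)^{\bar p}$, and so
$$u^q\le Cu^{q-1/\bar p}M\omega .$$
Since $q>1/\bar p$ and $u\to0$, we can choose $R$, independent of $\delta$, with $K(1_{\{|x|>R\}}u^q)\le M\omega/2$. Also $K(1_{\{|x|\le R\}}u^q)\le C_R\,\omega$. Hence $M\le2C_R$. Letting $\delta\to0$ gives
$$v\le Ce^{-\kappa|x|},\qquad u\le Ce^{-\kappa\bar p|x|}.$$

By (2) and (3), both $u$ and $v$ are at least $c(1+|x|)^{-N/2}e^{-|x|}$. Moreover $u(x)\ge c\min_{|y-x|\le1}v(y)^p$. These are the required lower bounds.

Suppose that the derivatives up to order $n$ are continuous and satisfy the claim. For $|\gamma|=n$ and every $\kappa<1$, we then have $|\partial^\gamma v^p|\le Ce^{-\kappa\bar p|x|}$ and $|\partial^\gamma u^q|\le Ce^{-\kappa|x|}$. Convolution with $\nabla G$ preserves these bounds. This proves the claim for order $n+1$. ∎

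By (2), $E:=\int u^{q+1}=\int u^qKv^p=\int v^{p+1}$. Define probability measures
$$d\mu_u=E^{-1}u^{q+1}dx,\qquad d\mu_v=E^{-1}v^{p+1}dx,$$
and let $H_u=L^2(\mu_u)$ and $H_v=L^2(\mu_v)$. Set
$$Pg=\frac{K(v^pg)}u,\qquad Qh=\frac{K(u^qh)}v,\qquad T=PQ .$$
Then $P1=Q1=1$.

Since $\bar pq>1$, we can fix $\kappa$ with $1-\bar p<\kappa<\min\{1,\bar p(q-1)\}$. Put $\tilde G=Ge^{\kappa|x|}\in L^1$. By Lemma 6, for some $\varepsilon_0>0$,
$$u^{q-1}\le Ce^{-\kappa|x|},\qquad v^{p-1}\le Ce^{(\kappa-2\varepsilon_0)|x|},\qquad |K(u^{q-1}\varphi)|\le Ce^{-\kappa|x|}\,\tilde G*|\varphi|. \tag{5}$$

**Lemma 7.** *The operator $Q:H_u\to H_v$ is compact, and its adjoint is $P$. The operator*
$$\Lambda\varphi=v^{p-1}K(u^{q-1}\varphi)$$
*is compact from $L^{q+1}$ to $L^{1+1/p}$, and it maps $L^2+L^\infty$ into $L^2$.*

*Proof.* A kernel bounded by $Ce^{-\varepsilon_0|x|}\tilde G(x-y)$ defines a compact operator on $L^t$ for $1<t<\infty$. Indeed, its restrictions to $\{|x|<n,\ 1/n<|x-y|<n\}$ are bounded with bounded support, and they converge to it in operator norm.

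The operator $Q$ is unitarily equivalent to the operator on $L^2(dx)$ with kernel $v^{(p-1)/2}(x)G(x-y)u^{(q-1)/2}(y)$. By (5), this kernel and the kernel of $e^{\varepsilon_0|x|}\Lambda$ both satisfy the bound above. The claims about $\Lambda$ now follow from Hölder's inequality, since $1+1/p<q+1$. Adjointness follows from the symmetry of $G$. ∎

**Lemma 8.** *After a translation, $u$ and $v$ are radial and nonincreasing.*

*Proof.* We use moving planes in integral form [CLO]. Fix a unit vector $e$. Let $\Sigma_\lambda=\{x\cdot e>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and write $u_\lambda(x)=u(x^\lambda)$. For $x\in\Sigma_\lambda$,
$$(u-u_\lambda)(x)=\int_{\Sigma_\lambda}\big[G(x-y)-G(x-y^\lambda)\big](v^p-v_\lambda^p)(y)\,dy. \tag{6}$$
The bracket is positive and at most $G(x-y)$. There is a similar formula for $v-v_\lambda$.

Put $h_\lambda=1_{\Sigma_\lambda}(1-u_\lambda/u)_+$, $g_\lambda=1_{\Sigma_\lambda}(1-v_\lambda/v)_+$ and $\Omega_\lambda=\{h_\lambda>0\}$. Since $1-t^p\le\max(p,1)(1-t)$ on $[0,1]$, and likewise for $q$,
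$$h_\lambda\le C1_{\Omega_\lambda}Pg_\lambda,\qquad g_\lambda\le CQh_\lambda .$$
Because $P$ is compact, $\|1_\Omega P\|\to0$ as $\mu_u(\Omega)\to0$. So there is $\delta>0$ such that $\mu_u(\Omega_\lambda)<\delta$ implies $h_\lambda=g_\lambda=0$. This applies to all large $\lambda$.

Let $\lambda_0$ be the infimum of those $\lambda$ for which $h_{\lambda'}=0$ for all $\lambda'\ge\lambda$. It is finite, because $u>0$ and $u\to0$. By continuity, $u\le u_{\lambda_0}$ and $v\le v_{\lambda_0}$ in $\Sigma_{\lambda_0}$.

If $v\not\equiv v_{\lambda_0}$, then (6) gives $u<u_{\lambda_0}$ throughout $\Sigma_{\lambda_0}$. Then $\mu_u(\Omega_\lambda)\to0$ as $\lambda\to\lambda_0$, which contradicts the definition of $\lambda_0$. So $u$ and $v$ are symmetric about $\partial\Sigma_{\lambda_0}$ and nonincreasing away from it. For every $e$, this hyperplane contains the barycentre of $\mu_u$. The lemma follows. ∎

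From now on the solution is centred at the origin.

## 4. Log-convexity and a correlation inequality

A smooth radial function is a smooth function of $z=r^2/2\in[0,\infty)$. A dot denotes $d/dz$. For $f>0$ put
$$\Phi(f)=f\,\frac{d^2}{dz^2}\log f=\ddot f-\frac{\dot f^2}f=\min_{c\in\mathbb R}\big(\ddot f+2c\dot f+c^2f\big).$$
We write $\Phi_-=\max(-\Phi,0)$.

Let $E_n^\tau$ denote $e^{\tau\Delta}$ acting on radial functions in $\mathbb R^n$. With respect to $\rho^{n-1}d\rho$, its kernel is
$$\frac1{2\tau}(r\rho)^{1-n/2}e^{-(r^2+\rho^2)/4\tau}\,I_{n/2-1}\Big(\frac{r\rho}{2\tau}\Big), \tag{7}$$
where $I_\alpha$ is the modified Bessel function.

**Lemma 9.** *Let $f>0$ be smooth, radial and nonincreasing, with $f,\dot f,\ddot f$ bounded. Then*
$$\frac d{dz}E_n^\tau f=E_{n+2}^\tau\dot f,\qquad \Phi(E_N^\tau f)\ge-E_{N+4}^\tau\big(\Phi_-(f)\big).$$

*Proof.* Expanding the Bessel function in (7), and viewing $f$ as a function of $z$, gives
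$$E_n^\tau f(z)=\sum_{k\ge0}e^{-z/2\tau}\frac{(z/2\tau)^k}{k!}\,M_{n/2+k}f,\qquad M_\alpha f=\int_0^\infty f(2\tau y)\frac{y^{\alpha-1}e^{-y}}{\Gamma(\alpha)}\,dy .$$
Integration by parts gives $M_{\alpha+1}f-M_\alpha f=2\tau M_{\alpha+1}\dot f$. So for every bounded $C^1$ function with bounded derivative,
$$\frac d{dz}E_n^\tau f=E_{n+2}^\tau\dot f,\qquad E_n^\tau f=E_{n+2}^\tau(f-2\tau\dot f). \tag{8}$$

Let $w=E_N^\tau f$, let $c$ be a constant, and put $b=1-2\tau c$. Applying (8) twice,
$$\ddot w+2c\dot w+c^2w=E_{N+4}^\tau\big(b^2\ddot f+2bc\dot f+c^2f\big)\ge b^2E_{N+4}^\tau\Phi(f).$$
The inequality holds because $b^2\ddot f+2bc\dot f+c^2f=b^2\Phi(f)+(b\dot f+cf)^2/f$.

At a given point, choose $c=-\dot w/w\ge0$. The left side then equals $\Phi(w)$ at that point. By (8), $b=(w+2\tau\dot w)/w=E_{N+2}^\tau f/w>0$. So $0<b\le1$, and the claim follows. ∎

**Proposition 10.** *We have $u'<0$ and $v'<0$ for $r>0$. Both $\log u$ and $\log v$ are convex functions of $z$.*

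*Proof.* For $\ell=1,2$ define
$$K_\ell\psi=\int_0^\infty r^\ell E^\tau_{N+2\ell}(r^{-\ell}\psi)\,\nu(\tau)\,d\tau .$$
With respect to $\rho^{N-1}d\rho$, the kernel of $r^\ell E^\tau_{N+2\ell}r^{-\ell}$ is (7) with $n=N$ and with the Bessel index raised by $\ell$. We have $0<I_{\alpha+1}<I_\alpha$ on $(0,\infty)$ for $\alpha\ge0$ [So]. So $K_1$ and $K_2$ have positive symmetric kernels, and the kernel of $K_2$ is strictly smaller.

By Lemma 9,
$$-u'=K_1\big(-(v^p)'\big),\qquad -v'=K_1\big(-(u^q)'\big).$$
In particular $u',v'<0$ for $r>0$.

Since $\Phi$ is a minimum of linear expressions, $\Phi(u)\ge\int\Phi(E_N^\tau v^p)\,\nu\,d\tau$. Also $\Phi(v^p)=pv^{p-1}\Phi(v)$. Put $y_u=r^2\Phi_-(u)$ and $y_v=r^2\Phi_-(v)$. Lemma 9 gives
$$y_u\le K_2(pv^{p-1}y_v),\qquad y_v\le K_2(qu^{q-1}y_u).$$

By Lemma 6, the integrals
$$Y_u=\int_0^\infty y_u\,|(u^q)'|\,r^{N-1}dr,\qquad Y_v=\int_0^\infty y_v\,|(v^p)'|\,r^{N-1}dr$$
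are finite. Using the symmetry of $K_2$ and the inequality $K_2|(u^q)'|<K_1|(u^q)'|=|v'|$, we get
$$Y_u\le\int_0^\infty pv^{p-1}y_v\,K_2|(u^q)'|\,r^{N-1}dr\le Y_v .$$
The last inequality is strict unless $y_v\equiv0$. In the same way $Y_v\le Y_u$, strictly unless $y_u\equiv0$. Hence $y_u\equiv y_v\equiv0$. ∎

**Lemma 11.** *Let $f,w$ be smooth positive radial functions that decay exponentially together with their derivatives. Suppose that $\log f$ and $\log w$ are convex in $z$. Then, for every $R>0$,*
$$\frac{\int_{|x|<R}f\,\Delta w}{\int_{|x|<R}fw}<\frac{\int_{|x|>R}f\,\Delta w}{\int_{|x|>R}fw}.$$

*Proof.* The functions $a=-\dot f/f$ and $b=-\dot w/w$ are nonincreasing. They are positive, because $f$ and $w$ tend to zero. So $c=ab/(a+b)$ is nonincreasing, and $0<c<b$.

Put $F=fw$. Then $-F'=r(a+b)F\ge0$, and $f'w'=r^2abF=rc\,(-F')$. Hence
$$-r^{N-1}f\Delta w=(r^NbF)'+c\,r^N(-F').$$
Integrate over $(0,R)$, use $c\ge c(R)$, and integrate by parts:
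$$-\int_0^Rf\Delta w\,r^{N-1}dr\ge\big(b(R)-c(R)\big)R^NF(R)+Nc(R)\int_0^RF\,r^{N-1}dr .$$
On $(R,\infty)$ we have $c\le c(R)$, and the same computation gives
$$-\int_R^\infty f\Delta w\,r^{N-1}dr\le-\big(b(R)-c(R)\big)R^NF(R)+Nc(R)\int_R^\infty F\,r^{N-1}dr .$$
So $-Nc(R)$ lies strictly between the two quotients. ∎

## 5. The spectral gap and nondegeneracy

### The dilation identity

Put $\theta_u=-x\cdot\nabla u/u$ and $\theta_v=-x\cdot\nabla v/v$. By Lemma 6, $\theta_u\in H_u$ and $\theta_v\in H_v$.

Let $w_\tau=e^{\tau\Delta}v^p$. The scaling of the heat equation gives
$$e^{\tau\Delta}(x\cdot\nabla v^p)=x\cdot\nabla w_\tau+2\tau\,\partial_\tau w_\tau .$$
Integrate against $\nu$, and integrate by parts in $\tau$. There are no boundary terms, since $\tau\nu$ vanishes at $0$ and at infinity. We obtain
$$\theta_u=pP\theta_v+2\zeta_u,\qquad \zeta_u=\frac1u\int_0^\infty w_\tau\,\eta\,\nu\,d\tau. \tag{9}$$
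In particular $\zeta_u\in H_u$. Exchanging the roles of $u$ and $v$ gives
$$\theta_v=qQ\theta_u+2\zeta_v. \tag{10}$$

We also record that
$$\Big(\theta_u-\frac N{q+1}\Big)u^{q+1}=-\frac{\operatorname{div}(x\,u^{q+1})}{q+1}. \tag{11}$$
So $\int\theta_u\,d\mu_u=N/(q+1)$, and likewise $\int\theta_v\,d\mu_v=N/(p+1)$.

By Lemma 4, $\zeta_u>-s$. Integrating (9) against $\mu_u$ gives $\frac N{q+1}>\frac{pN}{p+1}-2s$, that is, $Nd<2s$. This proves the nonexistence part of Theorem 1(a).

### The radial spectrum

Let $H_u^0\subset H_u$ be the subspace of radial functions with mean zero. Let $\mathcal C_u\subset H_u^0$ be the closed cone of nondecreasing functions. Define $H_v^0$ and $\mathcal C_v$ in the same way.

**Lemma 12.** *If $h\in\mathcal C_u\setminus\{0\}$, then $\langle\theta_u,h\rangle_{H_u}>0$ and $\langle\zeta_u,h\rangle_{H_u}>0$. The same holds with $v$ in place of $u$.*

*Proof.* Take $h$ right-continuous, and write
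$$h(r)-h(1)=\int_{(1,\infty)}1_{\{r\ge R\}}\,dh(R)-\int_{(0,1]}1_{\{r<R\}}\,dh(R).$$
For $\chi\in H_u$, multiply by $\chi-\int\chi\,d\mu_u$ and apply Fubini's theorem. This gives
$$\langle\chi,h\rangle_{H_u}=\int_{(0,\infty)}\operatorname{Cov}_{\mu_u}\big(\chi,1_{\{|x|>R\}}\big)\,dh(R).$$
So it suffices to show that the covariance is positive for every $R>0$.

For $\chi=\theta_u$, (11) shows that the covariance is a positive multiple of $R^Nu(R)^{q+1}$.

For $\chi=\zeta_u$, put
$$Z(\tau)=\int u^qw_\tau,\qquad \Pi_R(\tau)=\frac1{Z(\tau)}\int_{|x|>R}u^qw_\tau,\qquad d\pi=E^{-1}Z\,\nu\,d\tau .$$
Since $\int w_\tau\nu\,d\tau=u$, the measure $\pi$ is a probability measure, and
$$\operatorname{Cov}_{\mu_u}\big(\zeta_u,1_{\{|x|>R\}}\big)=\operatorname{Cov}_\pi(\eta,\Pi_R).$$

By Proposition 10 and Lemma 9, both $u^q$ and $w_\tau$ are log-convex in $z$. Since $\partial_\tau w_\tau=\Delta w_\tau$, Lemma 11 says that
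$$\frac d{d\tau}\log\int_{|x|<R}u^qw_\tau<\frac d{d\tau}\log\int_{|x|>R}u^qw_\tau .$$
So $\Pi_R$ is strictly increasing. By Lemma 4, $\eta$ is strictly increasing too. Their covariance is therefore positive. The proof for $v$ is the same. ∎

**Proposition 13.** *Let $\sigma$ be the norm of $Q:H_u^0\to H_v^0$. Then $pq\,\sigma^2<1$.*

*Proof.* Assume $\sigma>0$. The operators $P$ and $Q$ preserve means. By Lemma 5 and truncation, $Q\mathcal C_u\subset\mathcal C_v$ and $P\mathcal C_v\subset\mathcal C_u$.

On $H_u^0$, the operator $T=Q^*Q$ is compact and nonnegative, with norm $\sigma^2$. So $\sigma^{-2n}T^n$ converges to the orthogonal projection onto its top eigenspace. This projection preserves $\mathcal C_u$. It does not vanish on $\mathcal C_u$, because $\mathcal C_u$ spans a dense subspace of $H_u^0$.

Hence there is $h\in\mathcal C_u\setminus\{0\}$ with $Th=\sigma^2h$. With $g=Qh/\sigma\in\mathcal C_v\setminus\{0\}$, we have $Qh=\sigma g$ and $Pg=\sigma h$.

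By Lemma 12, $X=\langle\theta_u,h\rangle_{H_u}$ and $Y=\langle\theta_v,g\rangle_{H_v}$ are positive. Pair (9) with $h$ and (10) with $g$, and use Lemma 12 again:
$$X=p\sigma Y+2\langle\zeta_u,h\rangle>p\sigma Y,\qquad Y=q\sigma X+2\langle\zeta_v,g\rangle>q\sigma X .$$
Multiplying these inequalities gives $pq\,\sigma^2<1$. ∎

### Proof of Theorem 1(b)

Let $(\varphi,\psi)$ solve the linearized system. Since $u^{q-1}\varphi\in L^2$, we have $\psi=qK(u^{q-1}\varphi)$. By Lemma 7, $v^{p-1}\psi=q\Lambda\varphi\in L^2$. So $\varphi=pq\,K\Lambda\varphi$. Thus $h=\varphi/u$ belongs to $H_u$ and satisfies $h=pq\,Th$.

For each unit vector $e$, the function $\chi_e=-\partial_eu/u$ satisfies the same equation. It is positive on $\Sigma=\{x\cdot e>0\}$. After subtracting a combination of these functions, we may assume that $h$ is orthogonal to all of them. We must show that $h=0$.

Let $h_e$ be the odd part of $h$ under reflection in $\partial\Sigma$. As in (6), $T$ acts on odd functions as a self-adjoint operator $T_e$ on $L^2(\Sigma,\mu_u)$ with a strictly positive kernel. Hence
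$$|h_e|=pq\,|T_eh_e|\le pq\,T_e|h_e|\quad\text{on }\Sigma .$$
Both sides have the same integral against $\chi_e\,d\mu_u$, so equality holds. Therefore $h_e$ has one sign on $\Sigma$. Since $h_e\perp\chi_e$, we get $h_e=0$.

This holds for every $e$, so $h$ is radial. It has mean zero, because $T1=1$ and $pq\ne1$. Proposition 13 now gives $h=0$. ∎

## 6. Existence and uniqueness

Assume $Nd<2s$. Put $t_0=1+1/p$ and $t_1=q+1$, so that
$$\frac1{t_0}-\frac1{t_1}=\frac q{q+1}-\frac1{p+1}=d .$$
For nonzero $w\ge0$ in $L^{t_1}$ define
$$S(w)=K\big((Kw^q)^p\big),\qquad \mathcal T w=\frac{S(w)}{\|S(w)\|_{t_1}},\qquad J(w)=\|Kw^q\|_{p+1}.$$
These maps are continuous by (4).

Let $\mathcal M$ be the set of nonnegative, radial, nonincreasing functions with $\|w\|_{t_1}=1$. It is closed and path connected. Convolution with $G$ preserves radial monotonicity, so $\mathcal T\mathcal M\subset\mathcal M$.

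### Step 1. Fixed points correspond to solutions

Let $\mathcal Tw=w$, where $w$ need not be radial. The map $S$ is homogeneous of degree $pq\ne1$. So exactly one positive multiple $u$ of $w$ satisfies $S(u)=u$. With $v=Ku^q$, the pair $(u,v)$ satisfies (2).

We show that it is bounded. Choose $d'\in(d,2s/N)$ and define
$$\alpha_0=\frac1{q+1},\qquad \beta_n=(q\alpha_n-d')_+,\qquad \alpha_{n+1}=(p\beta_n-d')_+ .$$
Note that $\alpha_0=p(q\alpha_0-d)-d$. By induction and (4), we have $\alpha_n\le\alpha_0$, $u\in L^{1/\alpha_n}$ and $v\in L^{1/\beta_n}$. As long as $\alpha_{n+1}>0$,
$$\alpha_0-\alpha_{n+1}=pq(\alpha_0-\alpha_n)+(p+1)(d'-d).$$
So $\alpha_n=\beta_n=0$ for some $n$, and $u,v\in L^\infty$.

By (2), $u$ and $v$ are positive and uniformly continuous. They lie in $L^{q+1}$ and $L^{p+1}$ respectively, so they tend to zero. Thus $(u,v)$ is a solution.

Together with Lemmas 6 and 8, this gives a bijection between centred solutions and fixed points of $\mathcal T$ in $\mathcal M$.

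### Step 2. Every orbit in $\mathcal M$ accumulates at a fixed point

Let $w\ge0$ with $\|w\|_{t_1}=1$, and put $f=(Kw^q/J(w))^p$. Then $\|f\|_{t_0}=1$ and $\mathcal Tw=Kf/\|Kf\|_{t_1}$. By Hölder's inequality,
$$J(w)=\int w^qKf\le\|Kf\|_{t_1}=\int f\,K\big((\mathcal Tw)^q\big)\le J(\mathcal Tw). \tag{12}$$
The first inequality is an equality only if $\mathcal Tw=w$.

Let $w_n=\mathcal T^nw_0$ with $w_0\in\mathcal M$. By (12), the normalizing factors $\|Kf\|_{t_1}$ along the orbit are at least $J(w_0)>0$. By (4), the sequence $(w_n)_{n\ge1}$ is then bounded in $L^{t_0}\cap L^{t_2}$ for some $t_2>t_1$. Radial monotonicity gives
$$w_n(x)\le C\min\big(|x|^{-N/t_0},|x|^{-N/t_2}\big)\in L^{t_1}.$$
By Helly's selection theorem and dominated convergence, a subsequence converges in $L^{t_1}$ to some $w\in\mathcal M$. Since $J(w_n)$ is nondecreasing, $J(\mathcal Tw)=J(w)$. Hence $\mathcal Tw=w$.

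### Step 3. Every fixed point attracts a neighbourhood in $\mathcal M$

Let $(u,v)$ be a centred solution. We claim that, for $u+\varphi\ge0$ and $\varepsilon=\|\varphi\|_{t_1}\to0$,
$$S(u+\varphi)=u+pq\,K\Lambda\varphi+o(\varepsilon)\quad\text{in }L^{t_1}. \tag{13}$$
For $p\ge1$ this follows from the chain rule, because the power maps are $C^1$ between the relevant Lebesgue spaces.

Let $p<1$, and fix $\delta\in(0,1)$. Since $q>1$, we can write
$$(u+\varphi)^q=u^q+qu^{q-1}\varphi_1+\varphi_2,\qquad|\varphi_1-\varphi|\le\delta|\varphi|,\qquad|\varphi_2|\le C_\delta|\varphi|^q .$$
Then $K(u+\varphi)^q=v+\psi+K\varphi_2$, where $\psi=qK(u^{q-1}\varphi_1)$. We estimate three errors in $L^{t_0}$.

First, the function $y\mapsto y_+^p$ is $p$-Hölder. So by (4),
$$\big\|(v+\psi+K\varphi_2)^p-(v+\psi)_+^p\big\|_{t_0}\le\|K\varphi_2\|_{p+1}^p\le C_\delta\,\varepsilon^{pq}=o(\varepsilon).$$

Second, for $0<b\le1$ we have $|(1+y)_+^p-1-py|\le C|y|^{1+b}$ on $\mathbb R$. So by (5),
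$$\big|(v+\psi)_+^p-v^p-pv^{p-1}\psi\big|\le C\,v^{p-1-b}e^{-(1+b)\kappa|x|}\,\big(\tilde G*|\varphi|\big)^{1+b}.$$
Choose $b$ so small that $(1+b)t_0\le t_1$ and $v^{p-1-b}e^{-(1+b)\kappa|x|}$ decays exponentially. This is possible because $\kappa>1-p$. By Hölder's inequality, the $L^{t_0}$ norm of the right side is $O(\varepsilon^{1+b})$.

Third, $pv^{p-1}\psi=pq\,\Lambda\varphi_1$. By Lemma 7, this differs from $pq\,\Lambda\varphi$ by at most $C\delta\varepsilon$.

Applying $K$, and letting first $\varepsilon\to0$ and then $\delta\to0$, proves (13).

Normalizing (13) gives
$$\|u\|_{t_1}\,\mathcal T(u+\varphi)=u+D\varphi+o(\varepsilon),\qquad D\varphi=pq\,u\Big(Th-\int Th\,d\mu_u\Big),\quad h=\frac\varphi u .$$
Here $h\in H_u$ by Hölder's inequality. By Lemma 7, $D$ is compact on the radial subspace of $L^{t_1}$.

Suppose $D\varphi=\lambda\varphi$, with $\lambda\in\mathbb C\setminus\{0\}$ and $\varphi\ne0$ radial. Then $h$ has mean zero, and so $pq\,Th=\lambda h$. By Proposition 13, $|\lambda|\le pq\,\sigma^2<1$.

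Thus $D$ has spectral radius less than one, and it has norm less than one for some equivalent norm. Hence every orbit in $\mathcal M$ that starts close enough to $u/\|u\|_{t_1}$ converges to that point.

### Step 4. Proof of Theorem 1(a)

By Steps 2 and 3, every orbit in $\mathcal M$ converges to a fixed point. By Step 3 and the continuity of $\mathcal T$, the basin of attraction of each fixed point is open in $\mathcal M$. These basins are disjoint and cover the connected set $\mathcal M$. So there is exactly one fixed point.

By Step 1, there is exactly one solution up to translation. Its smoothness, symmetry and strict monotonicity were proved in Lemma 6, Lemma 8 and Proposition 10. ∎

### Proof of Corollary 2

Take $p=q$. If $(u,v)$ is the centred solution, then so is $(v,u)$. Hence $u=v$. Positive decaying solutions of the single equation correspond to solutions $(u,u)$ of (1). For the kernel, apply Theorem 1(b) to the pair $(\varphi,\varphi)$. ∎

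### Proof of Corollary 3

Consider the problem of maximizing $\int gKf$ subject to $\|f\|_{1+1/p}=\|g\|_{1+1/q}=1$. It is symmetric in $p$ and $q$, so we may assume $p\le q$. Its value is the supremum of $J(w)$ over $w\ge0$ with $\|w\|_{q+1}=1$. By Riesz's rearrangement inequality we may restrict to $w\in\mathcal M$. By (12) and Step 4, the supremum is attained at the fixed point.

Conversely, let $(f,g)$ be a maximizer. Since $G>0$, we may assume $f,g\ge0$ after a common change of sign. Write $g=w^q$. Then $J(w)$ is maximal, so (12) gives $\mathcal Tw=w$. By Step 1, Theorem 1 and the equality case of Hölder's inequality, $(f,g)$ is a normalized translate of $(v^p,u^q)$.

For the first inequality, take $p=1/(t_0-1)$, $q=t_1-1$ and $f=\mathcal P\phi$. The extremals are then the multiples of translates of $Kv^p=u$.

For the second inequality, take $p=q=t-1$. By duality, the square of the sharp constant is the norm of $K:L^{t/(t-1)}\to L^t$, and $u$ is an extremal. Let $\phi$ be any extremal and put $f=|\phi|^{t-2}\phi$. The inequality
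$$\|\phi\|_t^t\le\Big(\int fKf\Big)^{1/2}\|\mathcal P^{1/2}\phi\|_2$$
shows that $(f,f)$ is a maximizer after normalization. So $\phi$ is a multiple of a translate of $u$. ∎
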